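# The section conjecture for the Nori fundamental gerbe in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borne and Vistoli conjectured that the rational points of a proper curve of genus at least 2 over a finitely generated field correspond bijectively to the sections of its Nori fundamental gerbe. We prove this for every non-isotrivial curve over every finitely generated field of characteristic $p>0$. We also prove it over $\mathbb F_q((t))$, and over function fields in at least two variables over any perfect field of characteristic $p$. For isotrivial curves we describe all Nori sections in terms of rational points and Galois sections, and show that the conjecture can fail.

## 1. Introduction

A *curve* is smooth, proper and geometrically connected, unless we say otherwise. Let $X$ be a curve of genus at least 2 over a field $K$. Its Nori fundamental gerbe $X\to\Pi_X$ is the universal morphism to a profinite gerbe [BV15]. The groupoid $\Pi_X(K)$ of *sections* is the groupoid of $K$-valued fibre functors on the essentially finite bundles of $X$. The $K$-points of the maximal pro-étale quotient $\Pi_X^{\mathrm{et}}$ are Grothendieck's Galois sections.

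**Conjecture** ([BV15, Conjecture 9.8]). *If $K$ is finitely generated, then $X(K)\to\Pi_X(K)$ is bijective on isomorphism classes.*

In characteristic 0 this is Grothendieck's section conjecture. This paper treats characteristic $p$.

### Previous results

In characteristic $p$ the following was known.

* Borne and Vistoli proved injectivity [BV15, Proposition 9.6]. They observed that surjectivity can fail over finite fields.
* Watanabe [Wa] proved that the generic curve of genus $g\ge4$ has no Galois section. Both sides of the conjecture are then empty.
* On a related problem, Creutz and Voloch [CV] proved that the Brauer–Manin obstruction cuts out the rational points of a non-isotrivial curve of genus at least 2 over a global function field. Their theorem starts from an adelic point, which an abstract section does not supply.

In characteristic 0, Bresciani [Br] proved the analogue for the toric fundamental group over $p$-adic fields. The preprint [OAI] proves the $p$-adic section conjecture, and the conjecture over number fields for curves whose finite descent locus equals their set of rational points. Luo and Watanabe [LW] prove it for generic pointed curves of genus at least 3.

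To my knowledge, surjectivity in characteristic $p$ was open for all curves having a rational point, over both infinite finitely generated fields and local fields.

### New results

From now on $\operatorname{char}K=p>0$. Write $K^s\subset\bar K$ for separable and algebraic closures, and $\Gamma=\operatorname{Gal}(K^s/K)$. A superscript $s$ denotes base change to $K^s$.

Call $X$ *isotrivial* if $X^s$ descends to $\bigcap_n(K^s)^{p^n}$. This field is the algebraic closure of $\bigcap_nK^{p^n}$, as one sees from minimal polynomials. It is $\bar k$ if $K$ is finitely generated over a perfect field $k$, and $\bar{\mathbb F}_p$ if $K=\mathbb F_q((t))$. So this is the usual notion.

**Theorem A.** *Let $K$ be one of the following fields of characteristic $p$:*

* *a finitely generated field;*
* *a local field $\mathbb F_q((t))$;*
* *a finitely generated extension, of transcendence degree at least 2, of a perfect field.*

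*Let $X/K$ be a non-isotrivial curve of genus at least 2. Then $X(K)\to\Pi_X(K)$ is an equivalence of groupoids.*

Thus every $K$-valued fibre functor on the essentially finite bundles is the fibre at a unique rational point. A Galois section comes from a rational point exactly when it lifts to $\Pi_X$.

We prove a more general statement. Call $K$ *admissible* if $[K:K^p]<\infty$ and the following holds.

> **(B)** Any two nontrivial purely inseparable extensions of $K$, equal or not, split a common nonzero element of $\operatorname{Br}(K)$.

All the fields in Theorem A are admissible (Proposition 2.1). An isotrivial curve of genus at least 2 has a unique model over each subfield $K^{p^m}$ (Lemma 5.1). Call a $K$-point *constant* if it is a rational point of all these models. For a curve defined over $k=\bigcap K^{p^m}$, these are its $k$-points.

**Theorem B.** *Let $X$ be a curve of genus at least 2 over an admissible field $K$.*

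1. *If $X$ is not isotrivial, then $X(K)\to\Pi_X(K)$ is an equivalence.*
2. *If $X$ is isotrivial, there is an equivalence*
$$\Pi_X(K)\simeq\{\text{non-constant points of }X(K)\}\ \sqcup\ \Pi_X^{\mathrm{et}}(K).$$

**Corollary C.** *Let $X_0/\mathbb F_q$ be a curve of genus at least 2 with $X_0(\mathbb F_q)=\emptyset$. Over $K=\mathbb F_q(t)$, the curve $X=X_0\otimes K$ has a Nori section but no rational point.*

So non-isotriviality cannot be dropped, even over infinite fields. We make no claim that all Galois sections lift to $\Pi_X$.

### Method

The starting point is an idea of Borne and Vistoli's *Fundamental gerbes* [BV19, §13]. The fundamental gerbe of multiplicative type is dual to the Picard stack, and this duality *does not require geometric reducedness*. So the Brauer obstruction to descending a Galois-invariant torsion line bundle is an obstruction to sections, even on a non-reduced scheme. In addition, for proper varieties in characteristic $p$, the Nori gerbe absorbs all unipotent torsors ([BV19, §10], with a theorem of Tonini and Zhang).

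We apply these two principles to the universal torsor $Z\to X$ of a section. There they take the form
$$\operatorname{Pic}(Z^s)[p]=0,\qquad H^1(Z,\mathcal O)=0,$$
which we derive from a theorem of [ABETZ].

If $X$ is not isotrivial, we show that the normalization of $Z_{\mathrm{red}}$ acquires new inseparable constants. The vanishing of $H^1$ then forces $Z^s_{\mathrm{red}}$ to have exactly one non-normal point. The vanishing of Picard torsion, together with (B), forces that point to be rational.

Studying a section through its covers goes back to Nakamura and Tamagawa. Brauer obstructions on étale covers were used by Stix [St] and Bresciani [Br]. The use of $[p^n]$ on the Jacobian to detect isotriviality is familiar from the work of Abramovich, Buium and Voloch on the Mordell–Lang problem.

## 2. Three facts about fields

**Proposition 2.1.** *A field $K$ is admissible in each of the following cases:*

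1. *$K$ is perfect;*
2. *$[K:K^p]=p$ and $\operatorname{Br}(K)[p]\ne0$;*
3. *$p<[K:K^p]<\infty$, and $K$ has a nontrivial absolute value whose completion $\hat K$ is separable over $K$.*

*In particular, the fields of Theorem A are admissible.*

*Proof.* In case (1), condition (B) is vacuous. In case (2), every nontrivial purely inseparable extension contains $K^{1/p}$, and $K^{1/p}$ splits $\operatorname{Br}(K)[p]$.

In case (3), it suffices to find a nonzero class split by two given extensions $K(a^{1/p})$ and $K(b^{1/p})$ of degree $p$. If they coincide, we may replace the second by a different one. So assume $[K(a^{1/p},b^{1/p}):K]=p^2$. For $\epsilon\in K$ consider the classical algebra
$$D_\epsilon=K\langle u,v\rangle/(u^p-a,\ v^p-b,\ vu-uv-\epsilon).$$
It has basis $u^iv^j$ for $0\le i,j<p$, and its structure constants are polynomials in $\epsilon$.

For $\epsilon\neq0$ it is central simple of degree $p$. Indeed, letting $u-a^{1/p}$ and $v-b^{1/p}$ act on $\bar K[t]/(t^p)$ by $t$ and $\epsilon\,d/dt$ identifies $D_\epsilon\otimes\bar K$ with $M_p(\bar K)$. Both given extensions are maximal subfields of $D_\epsilon$, so both split it.

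Since $\hat K/K$ is separable, $D_0\otimes\hat K$ is a field. Its absolute value is a norm on the common underlying space $\hat K^{p^2}$ of all the algebras $D_\epsilon\otimes\hat K$. There is a constant $C$ such that the products satisfy
$$|x\cdot_\epsilon y-x\cdot_0y|\le C|\epsilon|\,|x|\,|y|\qquad(|\epsilon|\le1).$$
As $|x\cdot_0y|=|x||y|$, the algebra $D_\epsilon$ has no zero divisors for small $\epsilon\ne0$. Its Brauer class is then nonzero.

Finite fields fall under (1). Local and global function fields fall under (2), by class field theory. The remaining fields of Theorem A fall under (3): take the valuation of a prime divisor on a normal model. Its valuation ring is excellent, so $\hat K/K$ is separable. ∎

**Lemma 2.2.** *Let $[F:F^p]<\infty$ and let $L/F$ be purely inseparable. If $A,B$ are intermediate fields with $L=A+B$ as additive groups, then $A=L$ or $B=L$.*

*Proof.* Suppose not. Then neither field contains the other, so $F_0=A\cap B$ is a proper subfield of both.

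Let $A_1,B_1,L_1$ be the intersections of $A,B,L$ with $F_0^{1/p}$. They are finite over $F_0$, because the degree of imperfection does not increase in algebraic extensions. Both $A_1$ and $B_1$ strictly contain $F_0=A_1\cap B_1$. Hence both are proper subfields of $L_1$.

Let $c\in L_1$, and write $c=a+b$ with $a\in A$ and $b\in B$. Then $a^p=c^p-b^p\in A\cap B$, and likewise $b^p\in A\cap B$. So $L_1=A_1+B_1$. With $d=[L_1:F_0]$ this gives $d\le 2d/p-1$, a contradiction. ∎

Call a discrete $\Gamma$-module *negligible* if it is $p$-primary torsion and its $H^1(\Gamma,-)$ vanishes. For an extension $E'/E$, put $\operatorname{Br}(E'/E)=\ker(\operatorname{Br}E\to\operatorname{Br}E')$.

**Lemma 2.3.**

1. *A $K^s$-vector space with a continuous semilinear $\Gamma$-action is negligible. Negligible modules are closed under extensions, quotients and filtered colimits.*
2. *For purely inseparable extensions $K\subset E\subset E'$ there is an isomorphism, natural in the pair $(E,E')$,*
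$$H^1\bigl(\Gamma,(E'^s)^\times/(E^s)^\times\bigr)\cong\operatorname{Br}(E'/E).$$

*Proof.* The first assertion of (1) is additive Hilbert 90. Closure under quotients follows from $\operatorname{cd}_p\Gamma\le1$ [Se, II.2.2, Proposition 3]. The other closure properties are formal.

For (2), the fields $E^s$ and $E'^s$ are separable closures of $E$ and $E'$, both with Galois group $\Gamma$. Apply Hilbert 90 in the long exact cohomology sequence. ∎

## 3. The universal torsor of a section

In §§3–6, $K$ is admissible and $X/K$ is a curve of genus at least 2. We use three published results.

* **(N1)** Pullback $\operatorname{Rep}\Pi_X\to\operatorname{Vect}X$ is fully faithful, and its image consists of the essentially finite bundles [BV15, Theorem 7.9].
* **(N2)** The formation of $\Pi_X$ commutes with separable algebraic extensions of $K$ [BV15, Proposition 6.1].
* **(N3)** Let $Y\to X$ be a torsor under a finite $K$-group scheme $H$, with $H^0(Y,\mathcal O)=K$. Then $Y$, reduced or not, has a Nori fundamental gerbe, namely $Y\to\Pi_X\times_{BH}\operatorname{Spec}K$ [ABETZ, Theorem I(3)].

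Fix $\xi\in\Pi_X(K)$ and put
$$Z=Z_\xi=X\times_{\Pi_X,\xi}\operatorname{Spec}K.$$
A $K$-point of $Z$ is a point $x\in X(K)$ together with an isomorphism from its section $\xi_x$ to $\xi$. Therefore **$X(K)\to\Pi_X(K)$ is an equivalence if and only if every $Z_\xi(K)$ has exactly one element.**

Let $G=\underline{\operatorname{Aut}}(\xi)$. Then $\Pi_X=BG$, and $Z\to X$ is a $G$-torsor. Write $G=\varprojlim G_i$ as the limit of its finite quotients, and $Z=\varprojlim Y_i$ with $Y_i\to X$ the induced $G_i$-torsor. By (N1),
$$H^0(Y_i,\mathcal O)=K[G_i]^G=K.$$
Hence $X_i=Y_i/G_i^0$ is a curve, finite étale over $X$. The map $Y_i\to X_i$ is a finite universal homeomorphism.

So $Z$ is universally homeomorphic to $\hat X=\varprojlim X_i$. In particular $Z$ is geometrically irreducible, and all its points except the generic one are closed.

**Proposition 3.1.**

1. *$H^0(Z,\mathcal O)=K$ and $H^1(Z,\mathcal O)=0$.*
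2. *$\operatorname{Pic}(Z^s)[p]=0$.*
3. *For every $n$, the pullback to $Z_{\bar K}$ of any local function on $X_{\bar K}$ is locally a $p^n$-th power.*

*Proof.* We first show:

$(*)$ *Every torsor on $Z$ under a finite $K$-group scheme $H$ is pulled back from $\operatorname{Spec}K$.*

Such a torsor comes from a morphism $Y_i\to BH$ for some $i$. Put $G^i=\ker(G\to G_i)$. By (N3), this morphism factors through the map $Y_i\to BG^i$ classifying the torsor $Z\to Y_i$. The composite $Z\to Y_i\to BG^i$ factors through $\operatorname{Spec}K$, which proves $(*)$. By (N2), the statement $(*)$ also holds for $Z^s$ over $K^s$.

(1) The first equality follows from $H^0(Y_i,\mathcal O)=K$. Let $\eta\in H^1(Y_i,\mathcal O)$. Its Frobenius iterates are linearly dependent, so some nonzero additive polynomial $P\in K[t]$ kills $\eta$. Thus $\eta$ comes from a torsor under the finite group scheme $\ker(P:\mathbb G_a\to\mathbb G_a)$. By $(*)$, its pullback to $Z$ comes from $H^1(K,\mathbb G_a)=0$. Now pass to the colimit over $i$.

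(2) A $p$-torsion line bundle on $Z^s$ comes from a $\mu_p$-torsor. By $(*)$ it is pulled back from $K^s$, so it is trivial.

(3) Embed $X^s$ in its Jacobian $J$. By $(*)$, the torsor $[p^n]:J\to J$ becomes trivial on $Z_{\bar K}$. So $Z_{\bar K}\to J_{\bar K}$ factors through $[p^n]$. The isogeny $[p^n]$ factors through the $n$-th relative Frobenius of $J_{\bar K}$, so it pulls local functions back to $p^n$-th powers. Finally, local functions on $X_{\bar K}$ extend locally to $J_{\bar K}$. ∎

We now fix the following notation:

* $T=Z_{\mathrm{red}}=\varprojlim Y_{i,\mathrm{red}}$;
* $M$ is the function field of $T$;
* $L$ is the algebraic closure of $K$ in $M$.

The extension $L/K$ is purely inseparable, since $T$ is geometrically irreducible. In dimension one, the maps $H^1(Y_i,\mathcal O)\to H^1(Y_{i,\mathrm{red}},\mathcal O)$ are surjective. Hence
$$H^1(T,\mathcal O)=0.\tag{3.1}$$

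**Proposition 3.2.** *$H^0(T,\mathcal O)=K$ and $\operatorname{Pic}(T^s)[p]=0$.*

*Proof.* Put $K'=H^0(T,\mathcal O)$, a subfield of $L$. Let $I$ be the nilradical of $Y_i^s$. In Zariski cohomology we have exact sequences of discrete $\Gamma$-modules
$$H^1(Y_i^s,1+I^{n+1})\to H^1(Y_i^s,1+I^n)\to H^1(Y_i^s,I^n/I^{n+1})\to0 .$$
By Lemma 2.3(1) and descending induction on $n$, the module $V_i=H^1(Y_i^s,1+I)$ is negligible. So is $V=\varinjlim V_i$.

Take the cohomology of
$$1\to1+I\to\mathcal O^\times_{Y_i^s}\to\mathcal O^\times_{Y^s_{i,\mathrm{red}}}\to1$$
and pass to the colimit. This gives an exact sequence
$$0\to(K'^s)^\times/(K^s)^\times\to V\to\operatorname{Pic}(Z^s)\to\operatorname{Pic}(T^s)\to0 .$$
Since $V$ is $p$-primary torsion, Proposition 3.1(2) shows that $V\to\operatorname{Pic}(Z^s)$ is zero. Therefore $\operatorname{Pic}(T^s)\cong\operatorname{Pic}(Z^s)$, which proves the second assertion.

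It also follows, by Lemma 2.3(2), that $\operatorname{Br}(K'/K)=H^1(\Gamma,V)=0$. Condition (B) gives $K'=K$. ∎

Let $F/K$ be an algebraic extension such that $T_F$ is reduced, hence integral. Let $\mathcal N_F$ be the integral closure of $\mathcal O_{T_F}$ in its function field $M\otimes_KF$. This field is purely inseparable over the function field of the normal scheme $\hat X_F$. So every germ of $\mathcal N_F$ has a $p^n$-th power in $\mathcal O_{T_F}$ for some $n$. In particular the stalks of $\mathcal N_F$ are local rings.

The normalization of $T_F$ is a limit of normal proper one-dimensional schemes. Hence $L_F=H^0(T_F,\mathcal N_F)$ is the algebraic closure of $F$ in $M\otimes_KF$. We have $L_K=L$, and $L_{K^s}=L^s$ by Galois descent. Put
$$\mathcal Q_F=\mathcal N_F/\mathcal O_{T_F}.$$

**Lemma 3.3.** *For any two distinct closed points $y,z\in T_F$, the map*
$$L_F\to\mathcal Q_{F,y}\oplus\mathcal Q_{F,z}$$
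*is surjective. In particular, if $L_F=F$ then $T_F$ is normal.*

*Proof.* By (3.1) and flat base change, $L_F\to H^0(T_F,\mathcal Q_F)$ is surjective. So it suffices to extend any $q\in\mathcal Q_{F,y}$ to a global section vanishing at $z$.

Choose $i$ and an open subset $U\subset X_{i,F}$ whose preimage $U'\subset T_F$ contains $y$ but not $z$, and such that $q$ extends to $U'$. The support $\Sigma$ of this extension is closed in $U'$ and misses the generic point.

The map $U'\to U$ is integral, so the image of $\Sigma$ is a finite set $\Sigma_0$ of closed points. Then $\Sigma$ is closed in the preimage of $\Sigma_0$, and hence closed in $T_F$. So the section extends by zero to $T_F$. ∎

Call $\xi$ *degenerate* if $T$ is geometrically reduced, and *nondegenerate* otherwise.

## 4. Nondegenerate sections come from points

**Proposition 4.1.** *If $\xi$ is nondegenerate, then $L\ne K$.*

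*Proof.* Suppose $L=K$. Then $T$ is normal by Lemma 3.3.

By MacLane's criterion, $M\otimes_KK^{1/p}$ is not reduced. Adjoin the $p$-th roots of a $p$-basis of $K$ one at a time. We obtain a field $K\subset F\subset K^{1/p}$ and an element $c\in K^{1/p}\setminus F$ such that $M\otimes F$ is a field and $M\otimes F(c)$ is not. This means that $c\in M\otimes F$, so $c\in L_F\setminus F$.

We have $(M\otimes F)^p\subset M$, so $L_F^p\subset L=K$. Hence $L_F$ is finite over $K$.

Since $H^0(T_F,\mathcal O)=F$ does not contain $c$, some stalk $\mathcal Q_{F,y}$ is nonzero. By Lemma 3.3, this stalk is finite-dimensional over $K$.

Identify the underlying spaces of $T_F$ and $T$, and put $A=\mathcal O_{T,y}$. This is a valuation ring of rank one, since it is a localization of the integral closure of a discrete valuation ring in an algebraic extension. As $A$-modules,
$$\mathcal Q_{F,y}\subset(M/A)\otimes_KF\cong(M/A)^{[F:K]}.$$
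Projecting to a suitable factor, we find $u\in M\setminus A$ with $\dim_K(Au/A)<\infty$. Then $u^{-1}$ lies in the maximal ideal of $A$, and $A/u^{-1}A\cong Au/A$. So $A/u^{-n}A$ is finite-dimensional for every $n$.

Let $f$ be a uniformizer of $X$ at the image of $y$. As $A$ has rank one, $f$ divides some $u^{-n}$. Therefore $d=\dim_KA/fA$ is finite.

Let $B$ be the local ring of $T_{\bar K}$ at a point over $y$. Then $f\neq0$ in $B$ by faithful flatness, and $\dim_{\bar K}B/fB\le d$. By Proposition 3.1(3), for every $n$ we can write $f=g^{p^n}$ with $g$ in the maximal ideal of $B$. By Nakayama's lemma, the chain
$$B\supset gB\supset g^2B\supset\dots\supset g^{p^n}B=fB\neq0$$
is strictly decreasing. So $p^n\le d$ for all $n$, a contradiction. ∎

**Theorem 4.2.** *If $\xi$ is nondegenerate, then $Z(K)$ has exactly one element.*

*Proof.* Write $\mathcal N=\mathcal N_{K^s}$ and $\mathcal Q=\mathcal Q_{K^s}$.

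*Step 1: $T^s$ has exactly one non-normal point.* By Propositions 3.2 and 4.1,
$$H^0(T^s,\mathcal O)=K^s\ne L^s=H^0(T^s,\mathcal N).$$
So there is at least one non-normal point.

Suppose $y\neq z$ are two such points. Put $A=L^s\cap\mathcal O_{T^s,y}$ and $B=L^s\cap\mathcal O_{T^s,z}$. These are $K^s$-subalgebras of an algebraic extension, hence fields. They are the kernels of the maps from $L^s$ to $\mathcal Q_y$ and to $\mathcal Q_z$. By Lemma 3.3, both are proper subfields of $L^s$.

Given $c\in L^s$, Lemma 3.3 also provides $b\in L^s$ with image $(c,0)$ in $\mathcal Q_y\oplus\mathcal Q_z$. Then $b\in B$ and $c-b\in A$. So $L^s=A+B$, contradicting Lemma 2.2.

Let $y$ be the unique non-normal point. It is fixed by $\Gamma$. At every other point of $T^s$ the local ring contains $L^s$, so the residue field is larger than $K^s$. Since $Z(K)=T(K^s)^\Gamma$, it remains to prove that the residue field of $y$ is $K^s$.

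Put $R=\mathcal O_{T^s,y}$ and $S=\mathcal N_y$. By Galois descent, their residue fields have the form $E^s\subset E'^s$, where $E\subset E'$ are the fields of $\Gamma$-invariants. The algebraic extension $E'/K$ is purely inseparable, because $E'\otimes_KK^s$ is a field. Also $L\subset E'$. We must show that $E=K$.

*Step 2: the natural map*
$$(L^s)^\times/(K^s)^\times\longrightarrow S^\times/R^\times\tag{4.1}$$
*is an isomorphism.* The sheaf $\mathcal N^\times/\mathcal O^\times$ is supported at $y$. So there is an exact sequence
$$0\to(L^s)^\times/(K^s)^\times\to S^\times/R^\times\to\operatorname{Pic}(T^s).$$
The middle group is $p$-primary torsion. By Proposition 3.2, the last map is zero.

*Step 3: $V'=(1+\mathfrak m_S)/(1+\mathfrak m_R)$ is negligible.* Let $R_i$ be the local ring of $Y^s_{i,\mathrm{red}}$ at the image of $y$, and let $S_i$ be its normalization. Then $S_i$ is a discrete valuation ring, finite over $R_i$. The group $\Gamma$ acts on both rings, and $R=\varinjlim R_i$ and $S=\varinjlim S_i$.

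For large $n$ we have $\mathfrak m_{S_i}^n\subset\mathfrak m_{R_i}$. So $(1+\mathfrak m_{S_i})/(1+\mathfrak m_{R_i})$ is a quotient of $(1+\mathfrak m_{S_i})/(1+\mathfrak m^n_{S_i})$. The latter is a successive extension of the semilinear $K^s$-vector spaces $\mathfrak m_{S_i}^j/\mathfrak m_{S_i}^{j+1}$. Passing to the colimit, Lemma 2.3(1) proves the claim.

*Step 4: $E=K$.* Reduction gives an exact sequence
$$0\to V'\to S^\times/R^\times\to(E'^s)^\times/(E^s)^\times\to0 .$$
By (4.1) and Step 3, the natural map
$$H^1\bigl(\Gamma,(L^s)^\times/(K^s)^\times\bigr)\to H^1\bigl(\Gamma,(E'^s)^\times/(E^s)^\times\bigr)$$
is injective. By Lemma 2.3(2), this is the restriction map
$$\operatorname{Br}(L/K)\to\operatorname{Br}(E'/E)\subset\operatorname{Br}(E).$$
So no nonzero element of $\operatorname{Br}(K)$ is split by both $L$ and $E$. Since $L\ne K$, condition (B) forces $E=K$. ∎

## 5. Degenerate sections force isotriviality

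An *$m$-th root* of $X$ is a curve $C/K$ with a purely inseparable $K$-morphism $C\to X$ of degree $p^m$. Since $C$ is smooth, such a morphism identifies $X$ with the Frobenius twist $C^{(p^m)}$. So an $m$-th root is the same thing as a model of $X$ over $K^{p^m}$.

We use two standard facts about curves of genus at least 2 [DM, §§1 and 5]. Their Isom-schemes over a field are finite étale. Curves with level-$\ell$ structure, for a prime $\ell\ge3$ different from $p$, have a fine moduli scheme over $\mathbb F_p$.

**Lemma 5.1.**

1. *An $m$-th root $X^{[m]}$ is unique up to unique isomorphism. It exists over $K$ if it exists over $K^s$.*
2. *Let $X'\to X$ be a finite étale morphism of curves. Then $X'$ has an $m$-th root if and only if $X$ does, and in that case $X'^{[m]}=X'\times_XX^{[m]}$.*
3. *$X$ is isotrivial if and only if it has an $m$-th root for every $m$.*

*Proof.* (1) The points of an étale scheme do not change under a purely inseparable field extension. Applied to Isom-schemes over $K^{p^m}$, this gives uniqueness. The second assertion follows by Galois descent.

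For the rest we may assume $K=K^s$.

(2) If $X^{[m]}$ exists, then $X'\times_XX^{[m]}$ is an $m$-th root of $X'$. Conversely, suppose $X'$ has a model over $K^{p^m}$. Let $X''\to X$ be a Galois closure of $X'\to X$, with group $H$. The étale cover $X''\to X'$ descends to the model, by topological invariance of étale covers. The action of $H$ descends too, since the automorphism scheme is étale. The quotient by $H$ is a model of $X$ over $K^{p^m}$.

(3) A model over $\bigcap_m K^{p^m}$ gives a model over each $K^{p^m}$. Conversely, suppose all these models exist, and choose a level-$\ell$ structure on $X$. It descends to every model, because the $\ell$-torsion of the Jacobian is étale. So the residue field of the moduli point of $X$ maps into every $K^{p^m}$. Hence $X$ descends to $\bigcap_mK^{p^m}$. ∎

For isotrivial $X$, put $X^\flat=\varprojlim_mX^{[m]}$. The constant points of $X(K)$ are exactly those that lift to $X^\flat(K)$.

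**Proposition 5.2.** *If $\xi$ is degenerate, then $X$ is isotrivial and $T\cong\hat X\times_XX^\flat$ over $\hat X$.*

*Proof.* By Lemma 3.3 with $F=\bar K$, the scheme $T_{\bar K}$ is normal. Hence so is $T$. Therefore $T=\varprojlim C_i$, where $C_i$ is the normalization of $Y_{i,\mathrm{red}}$.

The morphism $T\to C_i$ is surjective. It is flat, because $T$ is integral and $C_i$ is a Dedekind scheme. So $T_{\bar K}\to C_{i,\bar K}$ is faithfully flat, and $C_{i,\bar K}$ is normal. Thus $C_i$ is smooth, and $C_i=X_i^{[m_i]}$ for some $m_i$.

The integers $m_i$ are nondecreasing in $i$, since $p^{m_i}$ is the inseparable degree of $C_i\to X$. They are unbounded: by Proposition 3.1(3), for each $n$ a local parameter of $X_{\bar K}$ becomes a $p^n$-th power in the function field of some $C_{i,\bar K}$, which forces $m_i\ge n$.

By Lemma 5.1, $X$ is isotrivial and $C_i=X_i\times_XX^{[m_i]}$. Now pass to the limit. ∎

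## 6. Proofs of the main results

**Proof of Theorem B(1) and Theorem A.** If $X$ is not isotrivial, every section is nondegenerate by Proposition 5.2. By Theorem 4.2, every $Z_\xi(K)$ has exactly one element. This proves Theorem B(1). Theorem A follows by Proposition 2.1. ∎

**Proof of Theorem B(2).** By Theorem 4.2, the groupoid of nondegenerate sections is equivalent to the set of points $x\in X(K)$ with $\xi_x$ nondegenerate. It remains to identify the degenerate sections, and to decide which points give them.

Let $\sigma\in\Pi_X^{\mathrm{et}}(K)$. Its fibre $\hat X_\sigma=X\times_{\Pi_X^{\mathrm{et}}}\operatorname{Spec}K$ is a $K$-form of the universal étale cover of $X^s$. Put
$$W_\sigma=\hat X_\sigma\times_XX^\flat.$$
This is a limit of curves, so it is geometrically integral and $H^0(W_\sigma,\mathcal O)=K$.

The scheme $W_{\sigma,\bar K}$ is simply connected and perfect. A torsor on it under a finite $\bar K$-group scheme reduces to the identity component by the first property. It is then trivial by the second, since a power of Frobenius kills torsors under an infinitesimal group.

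So every essentially finite bundle $\mathcal E$ on $X$ is trivial on $W_{\sigma,\bar K}$. By flat base change, the evaluation map
$$H^0(W_\sigma,\mathcal E)\otimes_K\mathcal O_{W_\sigma}\to\mathcal E|_{W_\sigma}\tag{6.1}$$
is an isomorphism. Thus $\mathcal E\mapsto H^0(W_\sigma,\mathcal E)$ is a fibre functor. It defines a section $\sigma^\flat\in\Pi_X(K)$, functorially in $\sigma$. This section has three properties.

* *It lifts $\sigma$.* If $\mathcal E$ comes from $\Pi_X^{\mathrm{et}}$, its pullback to $\hat X_\sigma$ is canonically $\sigma(\mathcal E)\otimes\mathcal O$.
* *It is degenerate.* The isomorphisms (6.1) define an $X$-morphism $W_\sigma\to Z_{\sigma^\flat}$. This morphism is dominant, as only the generic point of $Z_{\sigma^\flat}$ lies over that of $X$. So the function field of $(Z_{\sigma^\flat})_{\mathrm{red}}$ lies in that of $W_\sigma$, and is separable over $K$.
* *Every degenerate section $\xi$ with image $\sigma$ is isomorphic to it.* Here $\hat X=\hat X_\sigma$, so $T\cong W_\sigma$ by Proposition 5.2. Since $\mathcal E|_T=\xi(\mathcal E)\otimes\mathcal O_T$ canonically, we get $\xi(\mathcal E)=H^0(T,\mathcal E)=\sigma^\flat(\mathcal E)$.

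The functor $\Pi_X(K)\to\Pi_X^{\mathrm{et}}(K)$ is faithful, because a pro-infinitesimal group has no nontrivial $K$-point. Together with the three properties, this shows that it restricts to an equivalence from the degenerate sections to $\Pi_X^{\mathrm{et}}(K)$, with inverse $\sigma\mapsto\sigma^\flat$.

Finally, let $x\in X(K)$, and let $\sigma$ be its image in $\Pi_X^{\mathrm{et}}(K)$. If $\xi_x$ is degenerate, then $x$ lifts to $T(K)=W_\sigma(K)$, so $x$ is constant. Conversely, if $x$ is constant, then it lifts to $W_\sigma(K)$, and hence to $Z_{\sigma^\flat}(K)$. So $\xi_x\cong\sigma^\flat$ is degenerate. ∎

**Proof of Corollary C.** Every morphism $\mathbb P^1\to X_0$ is constant, so $X(K)=X_0(\mathbb F_q)=\emptyset$. The absolute Galois group of $\mathbb F_q$ is free, so $X_0$ has a Galois section. This induces a Galois section of $X$. By Theorem B(2), $\Pi_X(K)\ne\emptyset$. ∎
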